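\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\Delta}
\newcommand{\dg}{^\circ}
\newcommand{\conv}{\mathrm{conv}}

\begin{document}

\title{Convex Polytopes with Uniform Facets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A convex polyhedron with regular faces is either uniform or one of the $92$ Johnson solids. This paper solves the corresponding problem in every dimension $n\geq 5$. Assuming neither symmetry nor a circumscribed sphere, we determine all convex $n$-polytopes whose facets are uniform. Up to similarity, exactly $n+\lceil n/2\rceil+10$ of them fail to be uniform themselves. All the others are Cartesian products of Wythoffian polytopes and the known non-Wythoffian uniform polytopes of dimensions $3$ and $4$.
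\end{abstract}

\section{Introduction}

The \emph{uniform} convex polytopes are defined by induction, starting from the regular polygons. The facets must be uniform, and the symmetry group must be transitive on the vertices. The first condition prescribes the building blocks, while the second restricts the way they are put together. Monson and Schulte~\cite{ms} ask how prescribed blocks can be assembled into an abstract polytope, and find great freedom there. In this paper we return to the convex setting, drop the second condition altogether, and ask what can be assembled from uniform blocks.

In ordinary space the answer is well known. Johnson~\cite{joh} listed $92$ non-uniform solids, and Zalgaller~\cite{zal} proved that there are no more. In higher dimensions the problem was solved for \emph{regular} facets by R.~Blind and G.~Blind, who thereby confirmed Gosset's list of semiregular polytopes (see \cite{bl,bb}). For $n=4$ there are already hundreds of millions of examples~\cite{dm}. Recently Self~\cite{self} described the infinite families in the much wider class of polytopes with regular $2$-faces, leaving a finite but undetermined set of exceptions in each dimension.

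Our main result, Theorem~\ref{main}, is the complete answer for uniform facets and all $n\geq 5$. Thus the Johnson solids have just $18$ counterparts in dimension $5$, and $19$ in dimension $6$. The examples come from familiar operations, namely stacking pyramids, cupolas and prisms, and partial versions of Boole Stott's expansion (compare \cite{bs,joh,kl}). Our contribution is the proof that there is nothing else. The possible facets are determined along the way, and the only classification of uniform polytopes which we take as known is that for dimensions at most $4$.

Two of our tools are classical. One is the angle sum at a face of codimension $3$, as used in \cite{bl,gj,self}. The other is the dissection into elementary pieces from \cite{joh,zal}. After some preparation in Section~\ref{ang}, we describe the examples in Section~\ref{ex}. Section~\ref{wild} disposes of non-crystallographic faces. In Section~\ref{cross} we trace all the non-uniform examples to two special kinds of ridges, and in Section~\ref{wyt} we show that a polytope without such ridges comes from Wythoff's construction. Finally, Section~\ref{glue} reassembles the pieces.

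\section{Uniform Polytopes and their Dihedral Angles}\label{ang}

All polytopes are convex and all products are Cartesian. A polytope is \emph{indecomposable} if it is not a non-trivial product. The edges of a polytope with uniform facets have equal length, which we take to be $\sqrt2$. We write $\D^k$ for the regular $k$-simplex and $I=\D^1$, and put
\[ \theta_m=\arccos(1/m),\qquad \theta_2=60\dg,\quad \theta_3\approx70.53\dg,\quad \theta_4\approx75.52\dg .\]

We recall Wythoff's construction from \cite{cox,rp,max}. Let $W$ be a finite reflection group, with simple roots $r_i$ scaled so that $r_i\cdot r_i=2$, and with dual basis $\omega_i$. Ring at least one node in each component of its diagram. The convex hull of the orbit of the sum of the ringed $\omega_i$ is a uniform polytope, called \emph{Wythoffian}. Up to the action of $W$, its faces correspond to the subdiagrams with a ring in each component. The facet obtained by deleting node $i$ has outer normal $\omega_i$. At the ridge obtained by deleting $i$ and then $j$, the two facets have normals $\omega_i,\omega_j$ (\emph{first kind}), unless $i$ is unringed and joined only to $j$. In that case the normals are $\omega_i,\omega_i-r_i$ (\emph{second kind}). Edge vectors are roots, and the reflection in the perpendicular bisector of any edge is a symmetry. In type $B$ we assume that the end node on the branch marked $4$ is ringed, since otherwise type $D$ can be used.

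Call the antiprisms with at least $4$-gonal bases, the snub cube, the snub dodecahedron, the snub $24$-cell and the grand antiprism \emph{exceptional}. A \emph{standard} polytope is a product of Wythoffian and exceptional polytopes. Standard polytopes are uniform, and their faces are standard. The following is classical in dimension $3$. In dimension $4$ it is due to Conway and Guy~\cite{cg}, with a full proof by M\"oller~\cite{mo}.

\begin{theorem}\label{low}
Every uniform polytope of dimension at most $4$ is standard.
\end{theorem}

A Wythoffian polytope is \emph{tame} if its diagram has only components of types $A$, $B$, $D$, $E$ or $F_4$. Its faces are then tame, and any two of its edge vectors satisfy
\begin{equation}\label{roots}
u\cdot w\in\{0,\pm1,\pm\sqrt2,\pm2\}.
\end{equation}
The other indecomposable standard polytopes are \emph{wild}. They are the polygons $\{p\}$ with $p\neq3,4,6,8$, the polytopes of types $H_3$ and $H_4$, and the exceptional polytopes. All their dihedral angles are obtuse, and each of them but the pentagon has one exceeding $110\dg$. Angles below $120\dg$ occur only in the pentagon, at the base of an antiprism, and between two pentagons or two decagons in type $H_3$.

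Three tame polytopes need names. The \emph{expanded simplex} $\A_n$, the \emph{expanded cube} $\B_n$ and the \emph{expanded $24$-cell} $\F$ come from the diagrams $A_n$, $B_n$ and $F_4$ with the two end nodes ringed.

We say that $K$ is a \emph{cover} of $L$ if $L$ is a facet of $K$. Two covers of $L$ are \emph{equivalent} if an isometry fixing $L$ pointwise takes one to the other. A cover is \emph{thin of order $m$} if
\[ L=A\times B,\qquad K=A^+\times B, \]
where $A^+$ has a diagram of type $A_{m-1}$ and $A$ is obtained by deleting an end node. For example, $\D^{m-1}\times B$ is thin of order $m$ over $\D^{m-2}\times B$. The thin cover of order $2$ is the \emph{prism} $L\times I$.

\begin{lemma}\label{angles}
Let two facets $K,K'$ of a standard polytope $F$ meet in a ridge $L$ at the dihedral angle $\theta$.

{\rm(a)} If $\theta$ is acute, then $K,K'$ are equivalent thin covers of $L$, of order $m$ say, and $\theta=\theta_m$. Moreover $F=A^{++}\times B$, where the diagram of $A^{++}$ prolongs that of $A^+$ by an unringed node.

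{\rm(b)} If $K$ is thin and $\theta=90\dg$, then $K'=A\times B^+$ and $F=A^+\times B^+$ for some cover $B^+$ of $B$.

{\rm(c)} Let $F$ be tame, $K$ thin of order $m$, and $\theta$ obtuse. Then $\theta\geq180\dg-\theta_m$. If $K'$ has the form $A\times B^+$, then $\cos^2\theta\geq\frac{m-1}{2m}$, and even $\cos^2\theta\geq\frac{2(m-1)}{3m}$ unless $K'$ is the prism.

{\rm(d)} Let $F$ be tame, of dimension at least $3$. If $K,K'$ are simplices, then $F$ is a simplex or a cross-polytope. If $K=\D^k\times\D^{l-1}$ and $K'=\D^{k-1}\times\D^l$ extend the two factors of $L=\D^{k-1}\times\D^{l-1}$, with $k\geq l$, then $F$ is $\D^k\times\D^l$, $\A_{k+l}$, $\B_{k+1}$ {\rm(}with $l=1${\rm)} or $\F$ {\rm(}with $k=l=2${\rm)}.
\end{lemma}

\begin{proof}
At a ridge of the first kind, $\theta$ is right if $i,j$ lie in different components and obtuse otherwise. At a ridge of the second kind, $\cos\theta=|\omega_i|^{-2}-1$. Now $|\omega_i|<1$ only for an end node of a component $A_m$, where $|\omega_i|^2=m/(m+1)$. Also $|\omega_i|=1$ only for a coordinate vector in type $B$ or $D$, and then $K$ is not thin unless that component gives a cube. This proves (a) and (b).

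For (c), the normal $\bar r$ to $L$ in $K$ is the average of the $m-1$ edge vectors $e_i-e_m$ of $A^+$, and $|\bar r|^2=m/(m-1)$. Let $r'$ be an edge vector of $K'$ not parallel to $L$, with component $\bar r'$ perpendicular to $L$. The numbers $(e_i-e_m)\cdot r'$ lie all in $\mathbb Z$ or all in $\sqrt2\,\mathbb Z$, and their sum is not $0$. If they are equal, as happens when $K'=A\times B^+$, then $|\bar r\cdot \bar r'|\geq1$. Here $|\bar r'|^2\leq2$, and we can choose $r'$ with $|\bar r'|^2\leq3/2$ unless $K'$ is the prism. If they are not equal, the component of $r'$ along $A$ has squared length at least $(m-2)/(m-1)$. Hence $|\bar r'|^2\leq m/(m-1)$, while $|\bar r\cdot\bar r'|\geq1/(m-1)$. The bounds follow.

Part (d) is read off the diagrams. In the second statement we have two strings, ringed at their outer ends, whose inner ends are joined by a branch marked $2$, $3$ or $4$.
\end{proof}

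We shall recognize Wythoffian polytopes as follows.

\begin{lemma}\label{crit}
Suppose that for each edge $xy$ of a polytope $P$ with equal edges, the reflection $s_{xy}$ swapping $x$ and $y$ maps the set $N(x)$ of neighbours of $x$ into $N(y)$. Then $P$ is Wythoffian.
\end{lemma}

\begin{proof}
By symmetry $s_{xy}N(x)=N(y)$. Let $g$ be an isometry such that $gx$ is a vertex and $gN(x)=N(gx)$. For $y\in N(x)$ we get $gN(y)=s_{gx,gy}\,gN(x)=N(gy)$. By connectedness $g$ is a symmetry of $P$. Thus the reflections $s_{xy}$ are symmetries, and they generate a vertex-transitive group.
\end{proof}

\section{Caps, Towers and Partial Expansions}\label{ex}

Let $n\geq5$. In coordinates, $\A_n=\conv\{e_i-e_j \mid 0\leq i\neq j\leq n\}$. Its facets are the products of two simplices
\[ F_S=\conv\{e_i-e_j\mid i\in S,\ j\notin S\},\qquad \emptyset\neq S\subsetneq\{0,\ldots,n\}. \]
For $0\leq r\leq n$, define the \emph{partial expansion} of the cross-polytope as the Minkowski sum
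\[ \B_{n,r}=\conv\{\pm e_1,\ldots,\pm e_n\}+\sum_{i=1}^r\,[-e_i/\sqrt2,\;e_i/\sqrt2]. \]
Its facet normals are the non-zero vectors in $\{0,\pm1\}^r\times\{\pm1\}^{n-r}$. A normal with $s$ non-zero entries belongs to a facet $\D^{s-1}\times I^{n-s}$. Note that $\B_{n,0}$ is the cross-polytope and $\B_{n,n}=\B_n$.

There are four \emph{caps}, each with a distinguished facet as its \emph{base}:
\begin{center}
\begin{tabular}{lll}
the simplex & $\D^n$ & with base $\D^{n-1}$,\\
the pyramid & $\B_{n,0}\cap\{x_n\geq0\}$ & with base $\B_{n-1,0}$,\\
the simplicial cupola & $\A_n\cap\{x_0\geq0\}$ & with base $\A_{n-1}$,\\
the cubical cupola & $\B_n\cap\{x_n\geq1/\sqrt2\}$ & with base $\B_{n-1}$.
\end{tabular}
\end{center}
The cutting hyperplanes split no facet, and all dihedral angles at the base are acute. A \emph{tower} is a cap, or a cap standing on the prism over its base, or two equal caps joined base to base, either directly or through such a prism. Two simplicial cupolas can be placed in two ways, as mirror images or centrally symmetrically. There are therefore $18$ towers. Four of them, $\D^n$, $\B_{n,0}$, $\A_n$ and $\B_n$, are uniform. Two others are $\B_{n,1}$ and $\B_{n,n-1}$.

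Finally, let $k\geq l\geq1$ and $k+l=n-1$. Gluing $\D^{k+1}\times\D^l$ to $\D^k\times\D^{l+1}$ along $\D^k\times\D^l$ gives a \emph{double wedge}. It is convex, since at each ridge of the seam an acute angle meets a right angle. Its analogue for $n=3$ is the gyrobifastigium.

\begin{theorem}\label{main}
For $n\geq5$, a convex $n$-polytope has uniform facets if and only if it is standard or is similar to one of the following:

{\rm(a)} the $14$ non-uniform towers;

{\rm(b)} the $n-3$ partial expansions $\B_{n,r}$ with $2\leq r\leq n-2$;

{\rm(c)} the $\lfloor (n-1)/2\rfloor$ double wedges.
\end{theorem}

\noindent\textbf{Remarks}. The polytopes in (a)--(c) differ in their numbers of vertices or the shapes of their facets, except for two towers of which just one is centrally symmetric.

None of them is vertex-transitive. A double wedge and the doubled simplex have vertices of different degrees. In $\B_{n,r}$ with $0<r<n$, some vertices lie in $2^{n-r}$ simplicial facets and others in $2^{n-r-1}$. In the mirror double of the simplicial cupola, only the equatorial vertices lie in a ridge between two simplices. In each remaining tower, some vertices lie in a copy of the base, or of a prism over one of its facets, and others lie in no facet of that shape.

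Consequently, Theorem~\ref{main} in dimension $n$ implies that uniform $n$-polytopes are standard. By induction from Theorem~\ref{low}, we may assume from now on that \emph{$P$ is an $n$-polytope with standard facets, and $n\geq5$.}

\section{Cycles of Facets and Wild Faces}\label{wild}

Let $M$ be a face of $P$. Orthogonal projection along $M$, indicated by a bar, takes the tangent cone at $M$ to a pointed cone. Its extreme rays correspond to the covers of $M$ in $P$, and so we can speak of the angle between two covers. Covers are \emph{adjacent} if their rays span a $2$-face of the cone. We write $\vee$ for the smallest face containing given objects, and often name a cover by a vertex or edge vector which it adds to $M$. We need two standard properties of cones.

\medskip\noindent\textbf{L1}: The covers on which a linear function is positive form a connected graph under adjacency.

\medskip\noindent\textbf{L2}: For non-adjacent covers $a\neq b$, some cover $c$ adjacent to $b$ satisfies $\cos(c,a)>\cos(c,b)\cos(b,a)$.

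\medskip\noindent Indeed, after projecting along $b$, the ray $a$ is a non-negative combination of the neighbours of $b$.

When $\dim M=n-3$ the cone determines a convex spherical polygon, the \emph{cycle} at $M$. Its vertices are the covers of $M$. Its sides are the dihedral angles at $M$ of the facets of $P$, and its angles are dihedral angles of $P$. The perimeter is less than $360\dg$, and each side is at least $60\dg$. With Lemma~\ref{angles}(a) this gives

\medskip\noindent\textbf{L3}: If consecutive sides add up to at least $240\dg$, there is at most one more side. The same holds if they add up to at least $210\dg$ and the two end covers are inequivalent.

\medskip\noindent Lastly, spherical trigonometry and Cauchy's arm lemma give

\medskip\noindent\textbf{L4}: A convex quadrilateral $x_1x_2x_3x_4$ with given sides is determined by one angle, and at most one such quadrilateral has equal angles at $x_1$ and $x_2$. After projecting along $x_2$, the vector $x_4$ has positive inner product with the sum of the unit vectors along $x_1$ and $x_3$.

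\begin{lemma}\label{belt}
Let $E$ be a face of dimension at most $n-2$ which is wild or equal to $\F$. Suppose that each face congruent to $E$ is a factor of every facet containing it. Then $E$ is a factor of $P$.
\end{lemma}

\begin{proof}
Let $P'$ be the projection of $P$ along $E$. A facet containing $E$ has the form $E\times F'$, with $F'$ a facet of $P'$. So does its neighbour across any ridge $E\times K'$. By connectedness $E\times F'$ is a facet of $P$ for every facet $F'$ of $P'$. Suppose that $P\neq E\times P'$. Then some facet $E_0$ of $E$ is \emph{capped}, meaning that $P$ has points beyond the hyperplane of $E_0\times P'$.

Let $E_0$ be capped and let $K'$ be a ridge of $P'$. The cycle at $E_0\times K'$ has two consecutive right sides and is not a triangle. So it has exactly two more sides. One of them is acute, say $\theta_m$, and the other is less than $180\dg-\theta_m$. By Lemma~\ref{angles}(a), the cover between them is thin of order $m$ and has $E_0$ as a factor. It contains an edge vector whose component along $E$ is a positive multiple of the outer normal to $E_0$. As the dihedral angles of $E$ are obtuse, the facets adjacent to $E_0$ are capped too. Hence all facets of $E$ are capped.

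Next, $E_0$ is a factor of both facets belonging to these two sides. Otherwise an indecomposable factor of one of them would have two decomposable facets, one of them thin of order $m$, meeting at an angle below $180\dg-\theta_m$. Lemma~\ref{angles} and our list of wild angles rule this out. Thus for all $E_0$ and $F'$, the neighbour of $E\times F'$ across $E_0\times F'$ has the form $E_0\times F^*$.

Let $\phi$ be the largest dihedral angle of $E$, attained at a ridge $E_{00}\subset E_0$. Given $K'$, choose $F'\supset K'$ so that $E_0\times F^*$ supplies the acute side $\theta_m$. Then $F^*$ is thin of order $m+1$ over $F'$. The cycle at $E_{00}\times F'$ has consecutive sides $90\dg,\phi,90\dg$. Their end covers lean towards different facet normals of $E$, so they are distinct. The cycle therefore closes with an acute side, and
\[ \phi+\theta_{m+1}<180\dg. \]
This forces $E$ to be a pentagon and $m=2$, whichever $K'$ we take. So $F^*=\D^2\times K'$, with $\dim K'=n-4\geq1$. Now replace $K'$ by the ridge $I\times K'_0$ of $P'$, where $K'_0$ is a facet of $K'$. In its cycle the thin cover is $E_0\times\D^2\times K_0'$, of order $3$, a contradiction.
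\end{proof}

\begin{lemma}\label{five}
If $n=5$ and $P$ has a wild facet $E$, then $P=E\times I$.
\end{lemma}

\begin{proof}
We first find a neighbour of $E$ which is a prism perpendicular to $E$.

Suppose that $E$ has a pentagonal or decagonal face $L$. In a uniform $4$-polytope, $L$ lies between two prisms (in $L\times\{p\}$), or between a prism and another cell $K$ (at $90\dg$ in $K\times I$, otherwise at $162\dg$), or between two other cells (at $144\dg$). Let $K\supset L$ be a cell of $E$ which is not a prism. If the second facet on $K$ were not $K\times I$, two sides of the cycle at $L$ would total at least $288\dg$. The rest would be one acute side between prisms, so both sides would be $162\dg$, which is too much. Hence that facet is $K\times I$. By \textbf{L3} and the triangle inequality, the cycle is $(144\dg,90\dg,90\dg)$ or $(162\dg,90\dg,90\dg)$, as required.

The remaining choices for $E$ are the $600$-cell, its rectification and truncation, and the snub $24$-cell. Put $\psi=\arccos(-\sqrt{5/8})\approx142.24\dg$, so that $2\psi+\theta_4=360\dg$. Tetrahedra, octahedra and truncated tetrahedra are thin of order $4$ over a triangle. In a wild $4$-polytope the angles at such cells are at least $\psi$, so the bounds of Lemma~\ref{angles}(c) hold for them in all cases.

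Each of the last three polytopes has an icosahedral cell $K$. At least $12$ of its $20$ triangles adjoin a cell $K'$ which is thin of order $4$. These polytopes and $K\times I$ are the only uniform $4$-polytopes containing $K$. If two of the three met along $K$, some cycle would have two sides at least $\psi$ and a third at least $\theta_4$. So the neighbour is $K\times I$. The rest of the cycle at $K\cap K'$ is then shorter than $270\dg-\psi=\arccos(-\sqrt{3/8})$. It is thus a single side, and a right one by Lemma~\ref{angles}(c).

The $600$-cell has dihedral angle $240\dg-\theta_4$. A cycle through it has exactly two more sides, each below $120\dg$. If the cover between them is a tetrahedron, both equal $\theta_4$, against the triangle inequality. If it is neither a tetrahedron nor a prism, both are at least $180\dg-\theta_4$, which is too much. So it is a prism, and both sides are right.

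Now let $K\times I$ be a perpendicular neighbour, and let $K'$ be a cell of $E$ adjacent to $K$. In the cycle at $K\cap K'$ the prism cover is the pole of the side belonging to $E$. If the cycle is not a triangle, the next side is therefore acute. As $E$ has no angle below $120\dg$, the cycle closes with one more acute side. Then $K'$ is a prism and the angle of $E$ is below $150\dg$, which never happens at a prismatic cell. So the cycle is a triangle, and $K'\times I$ is a perpendicular neighbour too.

Thus $P$ has all the lateral facets of $E\times I$. If $P$ extended beyond the top of this prism, the part beyond would be a polytope with standard facets, one of them a copy of $E$. Its lateral facets would also be perpendicular to $E$, giving $P$ a dihedral angle of $180\dg$.
\end{proof}

\begin{proposition}\label{tame}
Either $P$ is standard or all its facets are tame.
\end{proposition}

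\begin{proof}
If some facet is not tame, choose a wild proper face $E$ of largest dimension. A copy of $E$ in a facet lies in an indecomposable factor of that facet. This factor is wild, and so equals $E$. Now Lemma~\ref{belt} or Lemma~\ref{five} shows that $P$ is a product of two of its proper faces.
\end{proof}

\section{Crossed Ridges and Twin Simplices}\label{cross}

From here on all facets of $P$ are tame. A \emph{cut} is a hyperplane section through the interior of $P$ which is tame and whose facets are ridges of $P$. We call $P$ \emph{elementary} if it has no cut. Let $P_0$ be another $n$-polytope with tame facets. If $P$ is elementary and all but at most one of the facets of $P_0$ are facets of $P$, then $P=P_0$.

A ridge between two simplices is a \emph{twin ridge}. A ridge $\D^{k-1}\times\D^{l-1}$ between facets $\D^k\times\D^{l-1}$ and $\D^{k-1}\times\D^l$ is a \emph{crossed ridge} of type $(k,l)$; here $k+l=n$. At a vertex of a crossed ridge, let $a$ and $b$ be the edge vectors which leave it in these two facets, and put $\sigma=-a\cdot b$. Since $\bar a\cdot\bar b=a\cdot b$,
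\begin{equation}\label{sig}
\sigma^2<|\bar a|^2|\bar b|^2=\frac{(k+1)(l+1)}{kl}.
\end{equation}
In $\D^k\times\D^l$, $\A_n$ and $\B_n$ we have $\sigma=0$, $1$ and $\sqrt2$, respectively. We use the letters $c$ and $d$ for edge vectors in the first and second factors of the ridge.

\begin{lemma}\label{cycles}
A cycle which has a side $\theta_m$ with $m\geq3$, and is not a triangle, is one of the following:

{\rm(i)} a \emph{trapezoid} $(\theta_m,90\dg,\theta,90\dg)$;

{\rm(ii)} a \emph{kite} $(\theta_m,\theta_m,90\dg,90\dg)$;

{\rm(iii)} a cycle with at most one non-acute side;

{\rm(iv)} $(\theta_3,\theta_3,90\dg,\phi)$ or $(\theta_m,90\dg,60\dg,\phi)$ with $\phi$ obtuse, in which every cover inequivalent to those on the given side is a prism.

\noindent If the given side belongs to a simplex, then the cycle is a trapezoid with $\theta=60\dg$ or $90\dg$, a kite, or a \emph{rhombus} of four simplices.
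\end{lemma}

\begin{proof}
With two non-acute sides there is room only for a quadrilateral. Consider the run of acute sides containing the given one. If it is flanked by right sides, we have (i) or (ii). By Lemma~\ref{angles}(c), adjacent acute and obtuse sides total at least $180\dg$. So otherwise the cycle is $(\theta_m,\theta_m,90\dg,\phi)$ or $(\theta_m,90\dg,\theta_{m'},\phi)$, and the remaining covers have the form $A\times B^+$. If they are not prisms, then $\cos\phi\leq-2/3$ and both acute sides are at least $\theta_3$, so the perimeter exceeds $360\dg$. The same happens in the first pattern if $m\geq4$, since $\cos\phi\leq-\sqrt{3/8}$. This leaves (iv).

Now suppose that the side belongs to a simplex, so that $m=n-1\geq4$. In (i) the side $\theta$ joins two prisms and is below $120\dg$. It remains to exclude two cycles.

The first is $(\theta_m,90\dg,60\dg,\phi)$, with vertices $a,c,b,w$ in this order. The perimeter bound shows that the last facet is $\A_{n-1}$, so $a\cdot w=-1$. Put $\sigma=-a\cdot b$. Then \textbf{L4} at $b$ gives
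\[ 1/\sqrt{m(m-1)}>(1-\sigma/2)\sqrt{2/3}, \]
whence $1<\sigma<2$. Let $c'$ be an edge vector of the face $\D^{m-2}$ carrying the cycle. Then $w^*=w+a-c'$ is an edge vector of $\A_{n-1}$ at the same vertex. Consider the cycle at $\D^{m-3}\times[0,w]$, where $c'$ has been omitted. It has a side of at least $\arccos(-2/3)$ from $w^*$ to $c'$, and a right side from $c'$ to $b$. Both $w^*$ and $b$ are thin of order $3$, and less than $2\theta_3$ remains. So they lie in a common facet. But $b\cdot w^*=1-\sigma$ violates (\ref{roots}).

The second consists of three simplices and a cross-polytope; the perimeter bound forces $m=4$. By \textbf{L4} both diagonals exceed $120\dg$. Let $F$ be a simplex next to the cross-polytope $G$. Every cycle through $F$ and $G$ has two simplicial covers at this same distance, so it is not a triangle and is again of this kind. Hence the other four neighbours of $F$ are simplices, making equal angles with $F$. A cycle through $F$ and two of them has a diagonal above $120\dg$. It is therefore neither a triangle nor the equiangular rhombus, and it too is of this kind. So each of the four neighbours plays the role of $F$ but adjoins more than one cross-polytope. We have just seen that this is impossible.
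\end{proof}

We shall compare $P$ with the models of Section~\ref{ex}. Suppose that three facets in a quadrilateral cycle of a model are facets of $P$, and that \textbf{L3} applies to them. Then the fourth is a facet of $P$ as well, by Lemma~\ref{angles}(a),(b). We call this step \emph{completion}. It is always available when two of the three sides are right. The \emph{tilt} of a neighbour of a facet $F$ is its dihedral angle with $F$.

\begin{lemma}\label{simplex}
Let a simplicial facet $F$ have a simplex or a prism as a neighbour, but no prism with $\sigma=0$. Then $F$ and at least $n-1$ of its neighbours are facets of one copy of $\D^n$, $\A_n$ or some $\B_{n,r}$.
\end{lemma}

\begin{proof}
Any two neighbours lie in a cycle with $F$. By Lemma~\ref{cycles} and \textbf{L4}, two simplices of equal tilt are placed as in $\D^n$ or $\B_{n,0}$. Likewise two prisms of equal tilt are placed as in $\A_n$ or $\B_n$.

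Suppose that some neighbour $G$ is neither a simplex nor a prism. Its cycles with the simplicial and prismatic neighbours are triangles. So these neighbours all have one shape and one tilt, and by Lemma~\ref{angles}(d), $G$ is the base of a pyramid or cupola to which they belong. Two such bases would be crossing sections of the same model. So $G$ is unique, and we are done.

Suppose that both simplices and prisms occur. Each mixed pair lies in a kite, so neighbours of the same shape have the same tilt. If one shape occurs just once, we are done. Otherwise both tilts are among those named above. If the simplices were placed as in $\D^n$, the kite would be that of the simplex standing on a prism, where $\sigma^2=2+2/n$. So they are placed as in $\B_{n,0}$, and the kites are those of $\B_{n,r}$.

Finally, let all neighbours have one shape. Only two kinds of cycles occur: triangle and rhombus, or the two trapezoids. Each kind has one \emph{symmetric tilt}, and if one of the two neighbours in such a cycle has this tilt, then so does the other. Among the other $n-1\geq4$ neighbours, two form the same kind of cycle with a given one, and so have equal tilts. Hence some neighbour $F_0$ has the symmetric tilt of one kind. All neighbours forming that kind of cycle with $F_0$ share its tilt. The rest have a common tilt which is symmetric for neither kind, so there is at most one of them.
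\end{proof}

\begin{lemma}\label{product}
If $P$ is elementary and has a crossed ridge of type $(k,l)$ with $\sigma=0$, then $P=\D^k\times\D^l$.
\end{lemma}

\begin{proof}
Let $k\geq2$, and consider the cycle at a facet $\D^{k-2}\times\D^{l-1}$ of the ridge. It has consecutive vertices $a,c,b$, and $b$ is the pole of the side $ac$. If it is a triangle, its third facet belongs to $P_0=\D^k\times\D^l$. Otherwise we call it \emph{deviant}. The next side $bw$ is then acute, and $w$ is adjacent to $a$ by \textbf{L3}. If $a\cdot w\leq-1$, then \textbf{L4} at $b$ gives $1/k>1/\sqrt3$. So $a\cdot w=0$, and
\[ w=g+\sqrt{\tfrac{l+2}{l+1}}\;\nu . \]
Here $g$ points from our vertex to the centroid of $\D^l$, and $\nu$ is the outer unit normal of the missing facet of $P_0$. The same applies with the factors interchanged, if $l\geq2$.

Suppose that two cycles are deviant, with vectors $w,w'$. If both come from the first factor, then $w,w'$ are the ends of an arc $(90\dg,\theta_k,90\dg)$ in another cycle, and
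\[ w\cdot w'=\frac{kl-l-2}{k(l+1)}\in(0,1). \]
The second factor is similar. If they come from different factors, the arc is $(\theta_l,90\dg,\theta_{k+1})$, with inequivalent ends, and
\[ w\cdot w'=-\sqrt{\frac{l+2}{(l+1)k(k+1)}}-\sqrt{\frac{k+2}{(k+1)l(l+1)}}\in(-1,0). \]
In either case \textbf{L3} puts $w,w'$ in a common facet, contrary to (\ref{roots}). So at most one cycle is deviant, and for $k,l\geq2$ we conclude that $P=P_0$.

For $l=1$ we must still find the top of the prism $P_0$. Consider the cycle at the upper end of the ridge between two lateral facets of $P_0$ which belong to $P$. It has two right sides and an acute side between simplices. If it is a triangle, the top is a facet of $P$. Otherwise it is the kite of a simplex standing on a prism. Lemma~\ref{simplex} applies to a simplex in this kite, and the model can only be $\D^n$. Then $P=\D^n$, which is absurd.
\end{proof}

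\begin{lemma}\label{modelA}
If $P$ is elementary and the model in Lemma~\ref{simplex} is $\A_n$, then $P$ is the simplicial cupola.
\end{lemma}

\begin{proof}
We may assume that $F_{\{1\}}$ and the $F_{\{1,j\}}$ with $j\geq2$ are facets of $P$. By completion, so is every $F_S$ with $1\in S$ and $0\notin S$. If $F_{\{0,1\}}$ or $F_{\{2,\ldots,n\}}$ is a facet too, completion gives all facets of a cupola except its base, and we are done. Suppose that neither is.

Let $H_i$ be the hyperplane $x_i=0$. By Lemma~\ref{cycles}, the neighbour of $F_{\{1\}}$ along $H_0$ is the section $\A_n\cap H_0$, or a prism perpendicular to $H_0$, or the mirror image of $F_{\{1\}}$ in $H_0$. The same holds for $F_{\{1,\ldots,n\}}$ and $H_1$. Completion in the corresponding towers carries these descriptions to the two neighbours of $F_{\{1,2\}}$ along $H_0$ and $H_1$.

Let $\nu_0,\nu_1$ be the unit normals to $H_0,H_1$ pointing away from $F_{\{1,2\}}$. Then $\nu_0\cdot\nu_1=1/n$. Unless it is the section, the neighbour along $H_i$ has at the vertex $e_2-e_3$ an edge vector
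\[ w_i=\sqrt2\,\nu_i\quad\mbox{or}\quad w_i=u_i+2\sqrt{1+1/n}\;\nu_i, \]
where $u_0=e_3-e_0$ and $u_1=e_1-e_2$. Either way, each of the two neighbours reaches beyond the other hyperplane. So neither is a section. The cycle at $F_{\{1,2\}}\cap H_0\cap H_1$ then has three right sides leading from $w_0$ to $w_1$, and these vectors lie in a common facet. But $0<w_0\cdot w_1\leq4(n+1)/n^2<1$.
\end{proof}

\begin{lemma}\label{modelB}
If $P$ is elementary and the model in Lemma~\ref{simplex} is some $\B_{n,r}$, then $P$ is a partial expansion, the pyramid or the cubical cupola.
\end{lemma}

\begin{proof}
The neighbours of a simplex in the model correspond to the coordinate directions. A \emph{wall} in direction $i$ is a facet of $P$ which is the base of a cap cut from the model by a hyperplane $x_i=\mathrm{const}$. It can exist only if the other coordinates are all expanded or all unexpanded. Walls in two different directions would cross.

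By Lemma~\ref{cycles} and \textbf{L4}, we can choose the model so that the last neighbour of $F$ belongs to it or is a wall, with one possible exception. All neighbours might be prisms, with the last, of direction $w$, forming a trapezoid with $\theta=60\dg$ with each of the others. But then a cycle at $\D^{n-4}\times[0,w]$ would be $(90\dg,\theta_{n-2},90\dg,180\dg-\theta_3)$, which is too long.

Suppose that the neighbours of $F$ in directions $i$ and $j$ belong to the model. We claim that, unless there is a wall in direction $i$, the next simplex of the model in direction $i$ is a facet of $P$, together with its neighbour in direction $j$. If $i$ is unexpanded, this follows from the cycle through $F$, which is a rhombus or a kite. If $i$ is expanded, consider the corresponding cycle at the far end of the prism. It has two consecutive right sides. If it is a triangle, its third facet is a wall. Otherwise it has two more sides. For unexpanded $j$ it is then the kite of the model. For expanded $j$ these two sides join a simplex and a prism which are at least $150\dg$ apart. So one of them is right and the other is acute but exceeds $60\dg$, and we have the trapezoid of the model. This proves the claim.

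If there is no wall, we obtain all the simplices of the model and their neighbours, and then all its facets by completion. If there is a wall, we move in the other $n-1$ directions only, and obtain all facets of a cap except its base.
\end{proof}

\begin{lemma}\label{climb}
If $P$ has a crossed ridge, then it has one with $\sigma=0$ or one of type $(n-1,1)$.
\end{lemma}

\begin{proof}
Suppose not, and choose a crossed ridge $M_0$ of type $(k,l)$ with $k$ as large as possible. Then $k\geq l\geq2$ and $k\geq3$. Let $M_0,\ldots,M_k$ be the facets of $F=\D^k\times\D^{l-1}$ which come from its first factor, and let $F_i$ be the neighbour of $F$ across $M_i$. For $i\geq1$, the cycle at $M_0\cap M_i$ has consecutive vertices $a,c,b$. By Lemma~\ref{cycles} and (\ref{sig}), there are the following possibilities.

\smallskip
\noindent(T) A triangle with $F_i=\A_{n-1}$, or a kite with $F_i\cong F$.

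\noindent(A), (R), (O) A trapezoid $a,c,b,w$ whose side $bw$ is acute, right or obtuse.
\smallskip

In a trapezoid $F_i=\D^{k-1}\times B_i$. Here $B_i=\D^l$ in case (A), and $B_i=\D^{l-1}\times I$ in case (R). In case (O) the side $bw$ is at least $180\dg-\theta_{l+1}$ and less than $180\dg-\theta_k$. So then $l=k\geq3$, and $B_i$ is neither a simplex nor a prism.

Let $\eta$ be the inner unit normal to $F$, and $\nu_i$ the outer unit normal to $M_i$ in $F$. Write the inner unit normal to $M_i$ in $F_i$ as $t_i\nu_i+h_i\eta$. In a trapezoid the side $bw$ has cosine $h_0h_i-t_0t_i/k$. In particular $t_i\neq0$ in cases (R) and (O).

Let $G$ be the neighbour of $F$ across a ridge $\D^k\times\D^{l-2}$, and let $\Lambda_i$ be the cycle at $M_i\cap G$. Its sides begin with $\gamma,90\dg,\phi_i$, belonging to $G,F,F_i$. By the symmetry of $G$, the side $\gamma$ and the shape of the cover $x$ at its free end do not depend on $i$. By the choice of $k$, the side $\gamma$ is not acute. Moreover $\phi_0=\theta_l$, and the vertices of $\Lambda_0$ begin with $x,a,d,b$.

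Let $i$ be of type (T), (R) or (O). Then $\phi_i$ is not acute, and it is obtuse for (O). So either $\Lambda_i$ is a triangle, or $\gamma=\phi_i=90\dg$ and it closes with one acute side. In both cases $x$ is equivalent to the cover at the free end of $\phi_i$.

For type (T) this says that $x$ is equivalent to $a$, so $\gamma\geq120\dg$. Then $\Lambda_0$ has room for at most one more side, an acute one. This is impossible, as $x$ and $b$ are inequivalent. So (T) does not occur.

Let $i$ be of type (R) or (O), so that $x$ has $\D^{k-1}$ as a factor. Suppose that $\gamma$ is obtuse. Then $\gamma>120\dg$ by Lemma~\ref{angles}(c), and $\Lambda_i$ is a triangle. The cycles $\Lambda_0$ and $\Lambda_i$ agree in two sides and the included angle, while $\phi_0\neq\phi_i$. So $\Lambda_0$ is not a triangle, and it closes with an acute side. Lemma~\ref{cycles} now gives $l=2$. Hence the type is (R), and $G=\A_{n-1}$ by the perimeter bound. Thus $w\cdot c=-1$, and $x$ is represented in $\Lambda_0$ by $w+c-a$. The closing side gives $1=x\cdot b=\sigma$. But for $\sigma=1$ the trapezoid of type (R) is that of the simplicial cupola standing on a prism, where $(w\cdot c)^2=2+2/n$. This is a contradiction.

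So $\gamma=90\dg$. Since $t_i\neq0$, the cycle $\Lambda_i$ is not a triangle. Hence the type is (R), and $\Lambda_i=(90\dg,90\dg,90\dg,60\dg)$. Write the unit prism direction of $G$ as $t\nu+h\eta$, where $\nu$ is the outer unit normal to $F\cap G$ in $F$. Then $hh_i=1/2$, and $t>0$ by the convexity of $\Lambda_i$.

Suppose that two indices $i,j$ have type (R). They have equal tilts. By \textbf{L3} their prism directions lie in a common facet, and the cosine $h_i^2-t_i^2/k$ between them is positive because $h_i>1/2$. So it equals $1/2$, and
\[ h_i^2=\frac{k+2}{2k+2},\qquad h_0=\frac1{k+1},\qquad h<t. \]
The inner product of $b$ with the prism direction of $G$ is then
\[ \sqrt{\tfrac{l+1}{l}}\;h_0h-\frac{t}{\sqrt{l(l-1)}}<0. \]
So $\Lambda_0$ closes with an obtuse side next to $\theta_l$, and is too long.

Therefore at least $k-1\geq2$ indices have type (A). They have equal tilts, so by \textbf{L4} the corresponding $F_i$ are placed as in $\A_n$, and then so is $F_0$. Thus $F=F_S$ with $|S|=k+1$, and $k$ of the facets $F_{S\setminus\{j\}}$ belong to $P$. Completion produces a simplex adjacent to a prism, that is, a crossed ridge of type $(n-1,1)$.
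\end{proof}

Lemmas~\ref{simplex}--\ref{climb} together give

\begin{proposition}\label{special}
An elementary polytope with a twin ridge or a crossed ridge is a cap, a partial expansion or a product of two simplices.
\end{proposition}

\section{Recovering Wythoff's Construction}\label{wyt}

In this section $P$ has tame facets and has no twin or crossed ridge. By Lemma~\ref{cycles}, every cycle through a simplicial facet is a triangle. If $n\geq6$ and $P$ has a face $\F$, then $P$ is Wythoffian by Lemma~\ref{belt}, since $F_4$ lies in no larger connected diagram of finite type. We exclude this case. For vertices $x,y$, put $q(x,y)=\frac12|x-y|^2$, so that edges have $q=1$.

Let $Z$ be a simplicial face with $k$ vertices. An \emph{apex} over $Z$ is a vertex $y$ such that $Z\vee y$ is a simplex covering $Z$. For two apexes,
\begin{equation}\label{apex}
\bar x\cdot\bar y=1+1/k-q(x,y).
\end{equation}

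\begin{lemma}\label{acute}
Let $k\leq n-2$ and let $y$ be an apex over $Z$. Let $Y$ be the set of covers $K$ of $Z$ for which $K\vee y$ is a simplex. If $K\notin Y$ is a cover of $Z$, then

{\rm(a)} the angle between $K$ and $Z\vee y$ is not acute;

{\rm(b)} $q(p,y)\geq q(p,z)$ for all vertices $p\in K$ and $z\in Z$;

{\rm(c)} $q(p,y)\geq2$ if $K$ is a simplex with apex $p$.
\end{lemma}

\begin{proof}
We use downward induction on $k$. First let $K$ be adjacent to $y$. Then $K\vee y$ is a proper face, and (a) and (c) follow from Lemma~\ref{angles}. The reflection swapping $y$ and $z$ preserves this face, so it moves no point of $K$ beyond the hyperplane of $K$. This is (b).

Next let $K$ be adjacent to another member $Z\vee y'$ of $Y$. If $k=n-2$, the cycle is a triangle and we are in the first case. Otherwise apply the induction hypothesis to the cover $K\vee y'$ of $Z\vee y'$ and the apex $y$. Statement (b) is inherited. So is (c): either $p$ is an apex over $Z\vee y'$, or $q(p,y)\geq q(p,y')\geq2$. For a simplex $K$, statement (a) follows from (c) and (\ref{apex}). For any other $K$ we have $\cos(K,y')\leq0$, and (a) for $K\vee y'$ reads $\cos(K,y)\leq\cos(K,y')\cos(y',y)\leq0$.

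By \textbf{L1}, statement (a) now holds for every $K\notin Y$. Among the covers outside $Y$ which are equivalent to a given one, choose $K$ at the least angle from $y$. It suffices to prove (b) and (c) for this $K$, since turning it away from $y$ does not decrease $q(p,y)$. If $K$ is not adjacent to $y$, then \textbf{L2} gives a neighbour of $K$ which either is acute with $y$, or is acute with $K$ and closer to $y$. By (a) and the choice of $K$, this neighbour lies in $Y$. So one of the cases above applies.
\end{proof}

Fix a vertex $v$, and let $V$ be the set of edge vectors at $v$. Write $u\sim w$ if $u\cdot w=1$. By Lemma~\ref{acute}, distinct vectors of $V$ satisfy $u\sim w$ or $u\cdot w\leq0$, and mutually related vectors span a simplicial face.

\begin{lemma}\label{tri}
If $x\sim u\sim y$ in $V$ and $x\neq y$, then either $x\sim y$, or $v+x$ and $v+y$ are opposite vertices of a proper face which is a cross-polytope containing $v$ and $v+u$. In the latter case $x\cdot y=0$ and $x+y-u\in V$.
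\end{lemma}

\begin{proof}
Take a maximal simplicial face $Z$ through the edge $u$ over which $v+x$ and $v+y$ are apexes. It is not a ridge, and it has $k\geq2$ vertices. If the two apexes are adjacent covers, use Lemma~\ref{angles}(d). If not, \textbf{L1} gives a third cover on which $\bar x+\bar y$ is positive. By Lemma~\ref{acute} it is an apex $v+p$ with $p\sim x$, say. Then (\ref{apex}) gives $q(v+p,v+y)<1+2/k\leq2$. So $p\sim y$, against the maximality of $Z$.
\end{proof}

In particular, if $x,y$ span a square face, then no $u$ satisfies $x\sim u\sim y$.

\begin{lemma}\label{square}
Let $M=\D^{k-1}\times\D^{l-1}$ be a face through $v$, with $3\leq k+l\leq n-1$, and let $M\vee a=\D^k\times\D^{l-1}$, where $a\in V$.

{\rm(a)} Any other cover of $M$ which is acute with $a$ is adjacent to it. It is thus an equivalent cover $M\vee w$ with $w\sim a$.

{\rm(b)} If $M\vee b=\D^{k-1}\times\D^l$ extends the second factor, then $M$, $a$ and $b$ lie in a proper face of one of the four kinds listed last in Lemma~\ref{angles}{\rm(d)}. If $a\cdot b>-1$, then $a\cdot b=0$ and the two covers are adjacent.
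\end{lemma}

\begin{proof}
Let $C,D\subset V$ span the two factors of $M$, and let $Z$ be the simplex spanned by $C$. Both parts are proved by downward induction on $k+l$.

(a) For $l=1$ this is Lemma~\ref{acute}, so let $l\geq2$. Let the cover $K$ be acute with $a$. By Lemma~\ref{acute} for $Z$, it has an edge vector $w$ related to $a$ and to all of $C$. Enlarge $C\cup\{w\}$ to a maximal set $C^+$ of edge vectors of $K$ which are related to each other and to $a$. Lemma~\ref{acute} for the simplex spanned by $C^+$ gives
\[ d\cdot\Big(a-\frac1{|C^+|+1}\sum_{u\in C^+}u\Big)\leq0\qquad(d\in D). \]
Since $a,d$ span a square, $d\cdot a=0$ and each $d\cdot u\leq0$. Hence $w\cdot d=0$.

No $u$ satisfies $w\sim u\sim d$. For otherwise, by Lemma~\ref{tri}, one of $u$ and $w+d-u$ would be related to both $a$ and $d$. Therefore the linear function given by
\[ \frac1{k+1}\Big(w+\sum_{c\in C}c\Big)+\frac1l\sum_{d\in D}d \]
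equals $1$ on $C\cup D\cup\{w\}$ and is less than $1$ on the rest of $V$. As $K$ is inscribed in a sphere, its edge vectors at $v$ lie in an affine hyperplane of their span. So there are no others, and $K=\D^k\times\D^{l-1}$.

If (a) fails, \textbf{L1} gives a path $a,w,w'$ of such covers with $w'$ not adjacent to $a$. By Lemma~\ref{tri}, $w\sim w'$, since otherwise $M\vee w\vee w'$ would contain $a$. If $k+l<n-1$, then $a$ and $w'$ are adjacent over $M\vee w$ by induction. They span a product of two simplices there, and so they are adjacent over $M$, a contradiction. If $k+l=n-1$, then $M\vee w$ is a ridge between two facets $\D^{k+1}\times\D^{l-1}$. The cycle at its facet $\D^k\times\D^{l-2}$ has two right sides, and an acute side next to one of them. This gives a crossed ridge.

(b) We may assume that $k\geq l$. If the covers are adjacent, use Lemma~\ref{angles}(d). If $k+l=n-1$ and they are not adjacent, one arc of the cycle between them is shorter than $180\dg$. It consists of an acute side and a right side, and gives a crossed ridge.

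So let $k+l\leq n-2$, and take a counterexample at $M$ with $\sigma=-a\cdot b$ least. By (a), $\sigma\geq0$. By induction, applied to $M\vee w$, no cover $w\sim a$ is both adjacent and perpendicular to $b$. The same holds with $a$ and $b$ interchanged.

Take a neighbour $w$ of $b$ as in \textbf{L2}. If it is not acute with $a$, then $w\sim b$ and $0\geq a\cdot w>-\sigma/2$. By minimality $w$ is adjacent and perpendicular to $a$, which we have excluded. So $w\sim a$ and $w\cdot b\leq-1$. Put $G=M\vee w\vee b$.

If $l=1$, then $G$ covers the simplex $Z\vee w$, and Lemma~\ref{acute}(b) gives $\sigma\geq1$. If $l\geq2$, then $n\geq6$ and $G=\A_{k+l}$. For $d\in D$ it has the edge vector $d^*=w+b-d\sim w$. By Lemma~\ref{tri}, $a\cdot d^*=1-\sigma$ is $0$ or $1$. If it were $1$, then $a$ would be an apex over the simplicial facet of $G$ spanned by $C$, $w$ and the $d^*$, and Lemma~\ref{acute}(b) would give $\sigma\geq1$. Thus $\sigma\geq1$ in all cases.

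Now apply \textbf{L1} to $\bar a/|\bar a|+\bar b/|\bar b|$. It is positive on a third cover, say $w\sim a$; the case $w\sim b$ is symmetric. This means that
\[ \frac1{\sqrt{k(k+1)}}+\sqrt{\frac l{l+1}}\;w\cdot b>0, \]
and so $w\cdot b>-1$. By minimality $w$ is adjacent and perpendicular to $b$, a contradiction.
\end{proof}

\begin{proposition}\label{wythoff}
A polytope with tame facets and without twin or crossed ridges is Wythoffian.
\end{proposition}

\begin{proof}
Let $a,b\in V$, and let $s$ be the linear reflection along $a$. By Lemma~\ref{crit} we must show that $sb$ is an edge vector at $v+a$. This is clear if $a,b$ lie in a proper face. Call the pair \emph{remote} if they do not.

Let $a,b$ be remote. Suppose that some $c\sim a$ has $c\cdot b>-1$ and is not remote from $b$. Lemma~\ref{tri} shows that $c\cdot b=0$. By Lemma~\ref{square}(b), $c$ and $b$ do not span a square. Yet $b+c$ attains its maximum over the edge vectors of the inscribed face $b\vee c$ at $b$ and at $c$. So it does so at some third vector $d$, and $c\sim d\sim b$. Then $d^*=b+c-d\in V$, and Lemma~\ref{tri} gives $a\cdot d=a\cdot d^*=0$. Thus
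\begin{equation}\label{path}
a\sim c\sim d\sim b\quad\mbox{and}\quad a\cdot b=-1.
\end{equation}

Now take a remote pair with $a\cdot b$ largest, and a neighbour $c$ of $b$ as in \textbf{L2}. If $c\not\sim a$, then $c\sim b$ and $c\cdot a>\frac12\,a\cdot b$, so (\ref{path}) applies with $a,b$ interchanged. If $c\sim a$, then either (\ref{path}) applies, or $a\cdot b\leq c\cdot b\leq-1$ by Lemma~\ref{acute}(b). Hence every remote pair has $a\cdot b\leq-1$.

For an arbitrary remote pair, \textbf{L1} gives a third vector $c$ with $c\cdot(a+b)>0$. Say $c\sim a$. Then $c\cdot b>-1$, so $c$ is not remote from $b$, and the symmetric conclusion (\ref{path}) holds. By Lemma~\ref{tri}, none of $c,d,d^*$ is remote from $a$. So $sc,sd,sd^*$ are edge vectors at $v+a$. By Lemma~\ref{tri} at that vertex, so is $sd+sd^*-sc=sb$.
\end{proof}

\section{Assembling the Elementary Pieces}\label{glue}

It remains to see how the pieces found in Propositions~\ref{special} and \ref{wythoff} can be fitted together.

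\begin{lemma}\label{pairs}
Let each of $P_1,P_2$ be a tame $n$-polytope, a cap or a partial expansion. Suppose that they meet in a common facet $Q$, and that at each facet of $Q$ their dihedral angles total less than $180\dg$. Then they are two caps with base $Q$, or a cap and the prism over its base $Q$, or the two halves of a double wedge.
\end{lemma}

\begin{proof}
First let both be tame. By Lemma~\ref{angles}, at each facet of $Q$ one angle is acute and the other is not obtuse. So we may write $P_1=A^{++}\times B$ and $Q=A^+\times B$. Only the first node of $A^{++}$ is ringed, since otherwise deleting it would give an obtuse angle along $Q$. Thus $A^{++}$ is a simplex. If $B$ is a point, then $P_2$ is a simplex or a prism. If not, $P_2$ is acute at all facets of $Q$ which come from $B$. The same argument shows that $B$ is a simplex, and we have a double wedge or a simplex standing on a prism.

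Next let $P_1$ be non-Wythoffian, with $Q$ not its base. Then $Q$ is a product of simplices and has at least five facets. At all but at most two of them, $P_1$ has an obtuse angle, between two facets placed as in $\A_n$, $\B_n$ or the product of a cross-polytope and a cube. By Lemma~\ref{angles}, $P_2$ cannot be tame. But then $P_2$ is of the same sort as $P_1$, and at some facet of $Q$ both angles are obtuse.

Finally let $P_1$ be the pyramid or a cupola, with base $Q$. We must exclude a tame $P_2$ other than the prism. The diagram of $P_2$ arises from that of $Q$ by joining a new node to some node $j$. Let $\omega_i$ now denote the fundamental weights for $Q$. The new simple root has component $-\omega$ along $Q$, where $\omega=\omega_j$ or $\sqrt2\,\omega_j$. For $i\neq j$, the angle of $P_2$ at the facet of $Q$ with normal $\omega_i$ is $90\dg+\psi_i(\omega)$, where
\[ \tan\psi_i(\omega)=\frac{\omega_i\cdot\omega}{|\omega_i|\sqrt{2-|\omega|^2}}. \]
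A lateral edge of the cap has component $-\omega_1$ along $Q$, where $\omega_1$ is a shortest fundamental weight. So the angle of the cap at the same facet is $90\dg-\psi_i(\omega_1)$. It suffices to find a facet normal $\omega_i$, with $i\neq j$, such that $\omega_i\cdot\omega_j\geq\omega_i\cdot\omega_1$.

For $Q=\B_{n-1}$ we must have $j=1$. For $Q=\A_{n-1}$, take $i=n-1$ if $j<n-1$, and $i=n-2$ otherwise; the inequality reads $j\geq1$ or $n-2\geq2$. For the cross-polytope, of type $D_{n-1}$, take a fork node $i\neq j$. Then $\omega_i\cdot\omega_1=1/2$, while $\omega_i\cdot\omega_j\geq\min\{1/2,(n-3)/4\}=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The listed polytopes have uniform facets. Conversely, by the induction in Section~\ref{ex} and Proposition~\ref{tame}, we may assume that $P$ has tame facets. Cut $P$ repeatedly until all pieces are elementary. The process ends because all ridges of the pieces are ridges of $P$. By Propositions~\ref{special} and \ref{wythoff}, each piece is tame, a cap or a partial expansion. If there is only one piece, we are done.

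Otherwise adjacent pieces meet in whole facets, and Lemma~\ref{pairs} applies to them. A pyramid or cupola is attached only along its base, and the prism over such a base only along its two ends. All other pieces are simplices or products of two simplices, and are attached only to pieces of this kind. Their dihedral angles are at least $60\dg$, so no three of them meet at a ridge. Hence a piece with two neighbours carries them on non-adjacent facets. It is therefore a prism with a cap at each end. So $P$ is a tower or a double wedge.
\end{proof}

\noindent\textbf{Remarks}. Among the non-uniform polytopes in Theorem~\ref{main}, only the pyramid and the doubled simplex have regular facets, in agreement with \cite{bl,bb}.

The hypothesis $n\geq5$ is essential. For example, the last inequality in Lemma~\ref{pairs} fails for $n=4$, and indeed an octahedral pyramid can be attached to the rectified $4$-simplex. The diminished $600$-cells of \cite{dm} supply a great many further examples. Dimension $4$ is now the only one in which the convex polytopes with uniform facets remain to be classified.

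\begin{thebibliography}{99}
\bibitem{bb} G.~Blind and R.~Blind, The semiregular polytopes, \emph{Comment. Math. Helv.} 66 (1991), 150--154.
\bibitem{bl} R.~Blind, Konvexe Polytope mit regul\"aren Facetten im $\mathbb R^n$ $(n\geq4)$, in \emph{Contributions to Geometry}, Birkh\"auser, 1979, 248--254.
\bibitem{bs} A.~Boole Stott, Geometrical deduction of semiregular from regular polytopes and space fillings, \emph{Verh. Konink. Akad. Wetensch. Amsterdam} 11 (1910).
\bibitem{cg} J.~H. Conway and M.~J.~T. Guy, Four-dimensional Archimedean polytopes, in \emph{Proc. Colloquium on Convexity, Copenhagen 1965}, 38--39.
\bibitem{cox} H.~S.~M. Coxeter, Wythoff's construction for uniform polytopes, \emph{Proc. London Math. Soc.} (2) 38 (1935), 327--339.
\bibitem{rp} H.~S.~M. Coxeter, \emph{Regular Polytopes}, 3rd ed., Dover, 1973.
\bibitem{dm} M.~Dutour Sikiri\'c and W.~Myrvold, The special cuts of the $600$-cell, \emph{Beitr\"age Algebra Geom.} 49 (2008), 269--275.
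\bibitem{gj} B.~Gr\"unbaum and N.~W. Johnson, The faces of a regular-faced polyhedron, \emph{J. London Math. Soc.} 40 (1965), 577--586.
\bibitem{joh} N.~W. Johnson, Convex polyhedra with regular faces, \emph{Canad. J. Math.} 18 (1966), 169--200.
\bibitem{kl} R.~Klitzing, Convex segmentochora, \emph{Symmetry Cult. Sci.} 11 (2000), 139--181.
\bibitem{max} G.~Maxwell, Wythoff's construction for Coxeter groups, \emph{J. Algebra} 123 (1989), 351--377.
\bibitem{mo} M.~M\"oller, \emph{Vierdimensionale Archimedische Polytope}, Dissertation, Universit\"at Hamburg, 2004.
\bibitem{ms} B.~Monson and E.~Schulte, Semiregular polytopes and amalgamated C-groups, \emph{Adv. Math.} 229 (2012), 2767--2791.
\bibitem{self} M.~Self, Convex polytopes with regular $2$-faces: infinite families and finitely many exceptions, arXiv:2612.03237 (2026).
\bibitem{zal} V.~A. Zalgaller, \emph{Convex Polyhedra with Regular Faces}, Consultants Bureau, 1969.
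\end{thebibliography}

\end{document}
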